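\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\e}{\mathbf{e}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Analyticity of the Ising correlation length]{Analyticity of the correlation length \\ for Ising ferromagnets in a magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The free energy of the ferromagnetic Ising model is known to be analytic in the temperature and the magnetic field away from the coexistence line. Much less is known about the correlation length. D'Alimonte and Gassmann recently showed that it is analytic in the temperature when the field is zero and the temperature is above the critical one. In this article we prove, for finite range ferromagnetic pair interactions on $\Z^d$, that the correlation length is jointly real analytic in the coupling constants, the field and the direction everywhere outside the coexistence set. This covers every non-zero field at every temperature, as well as the passage through zero field at high temperature. We also show that the correlation length cannot be extended differentiably across any part of the coexistence set. Thus in the plane of temperature and field it has exactly the same singular set as the free energy.
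\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq 2$ and let $S\subset\Z^d\setminus\{0\}$ be a finite set with $S=-S$ which generates $\Z^d$. We regard $\Z^d$ as a graph in which $uv$ is an edge if $u-v\in S$. Let $\Theta$ be the set of parameters $\theta=(J,h)$ where $h\in\R$ and $J=(J_y)_{y\in S}$ satisfies $J_y=J_{-y}>0$. For a finite set $\Lambda\subset\Z^d$ the \emph{Ising model} with couplings $J$ and magnetic field $h$ has partition function
\[
Z_\Lambda(\theta)=\sum_{\sigma\in\{\pm1\}^\Lambda}\exp\Big(\sum_{uv\subset\Lambda}J_{u-v}\sigma_u\sigma_v+h\sum_{u\in\Lambda}\sigma_u\Big).
\]
We denote the associated expectation by $\langle\cdot\rangle_{\Lambda,\theta}$ and its limit as $\Lambda\uparrow\Z^d$ by $\langle\cdot\rangle_\theta$. The \emph{magnetisation} is $M(J,h)=\langle\sigma_0\rangle_\theta$, and we put $M^*(J)=\lim_{h\downarrow0}M(J,h)$. The \emph{coexistence set} $\X$ is the closure in $\Theta$ of $\{(J,0):M^*(J)>0\}$, and we write $\Omega=\Theta\setminus\X$. If $J$ is fixed and multiplied by an inverse temperature $\beta$, then the \emph{coexistence line} is $\{(\beta,0):\beta\geq\beta_c\}$, where $\beta_c=\inf\{\beta:M^*(\beta J)>0\}$.

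The regularity of the free energy in $(\beta,h)$ is well understood. It is analytic for $h\neq0$ by the work of Lee and Yang \cite{ly} and Lebowitz and Penrose \cite{lp}, and Ott \cite{ott-pressure} proved for the nearest neighbour model that it is analytic at $(\beta,0)$ for all $\beta<\beta_c$. Its singular set is therefore the coexistence line. The subject of this paper is the corresponding question for the rate of decay of the truncated two-point function
\[
G_\theta(x)=\langle\sigma_0;\sigma_x\rangle_\theta=\langle\sigma_0\sigma_x\rangle_\theta-\langle\sigma_0\rangle_\theta\langle\sigma_x\rangle_\theta .
\]
For $\theta\in\Omega$ and $x\in\Z^d$ the limit
\[
m_\theta(x)=-\lim_{n\to\infty}\frac1n\log G_\theta(nx)
\]
exists and extends to a norm on $\R^d$. It is called the \emph{mass}, and for a unit vector $x$ its reciprocal is the \emph{correlation length} in the direction $x$.

It is generally expected that the mass is analytic in the absence of a phase transition. For example, its analyticity in the field is assumed in studies of the particle spectrum of the planar model, see \cite{xu}. This does not follow from the analyticity of the free energy. Indeed, Aoun, Ioffe, Ott and Velenik \cite{aiov} found exponentially decaying ferromagnetic interactions for which the mass has singularities, in $\beta$ or in $h$, inside the one-phase region.

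For interactions of finite range, cluster expansions apply when the temperature or the field is very large, and the planar nearest neighbour model is exactly solvable when $h=0$, see \cite{mw}. In other regimes the main tool is the Ornstein--Zernike theory developed in \cite{ccc,civ03,civ08}. With this method Campanino, Ioffe and Velenik \cite{civ03} proved that $m_\theta(x)$ is analytic in the \emph{direction} $x$ for each fixed $\beta<\beta_c$ at $h=0$, and Ott \cite{ott-field} did the same for each fixed $\beta$ and $h\neq0$. The strongest result on the dependence on the parameters is the following case of a recent theorem on the Potts and random-cluster models.

\begin{thm}[D'Alimonte and Gassmann \cite{dg}]\label{dg}
For the nearest neighbour model on $\Z^d$ with $h=0$, the mass is jointly analytic in the direction and in $\beta\in(0,\beta_c)$.
\end{thm}

When $h=0$ and $\beta<\beta_c$ the function $G_\theta$ is a connection probability in the random-cluster model. This is no longer so in a field, and to our knowledge the analyticity of the mass for $h\neq0$ has remained open outside perturbative regimes, even in the plane. We answer the question on the whole phase diagram. Let $\|\cdot\|_S$ denote the norm whose unit ball is the convex hull of $S$. For the nearest neighbour model this is the $\ell^1$ norm.

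\begin{thm}[Main theorem]\label{main}
The map $(\theta,x)\mapsto m_\theta(x)$ is real analytic on $\Omega\times(\R^d\setminus\{0\})$. Moreover, for $h>0$,
\begin{equation}\label{slope}
\frac{\partial}{\partial h}m_{(J,h)}(x)\geq 2M(J,h)\|x\|_S,
\end{equation}
and if $x\neq0$ then $\theta\mapsto m_\theta(x)$ has no differentiable extension to a neighbourhood of any point of $\X$.
\end{thm}

No symmetry under rotations or coordinate reflections is required. In the classical variables we obtain an exact description of the singular set.

\begin{cor}\label{cor1}
Fix $J$ and $x\neq0$. The function $(\beta,h)\mapsto m_{(\beta J,h)}(x)$ is real analytic on the complement of the coexistence line in $(0,\infty)\times\R$, and does not extend analytically to any point of that line.
\end{cor}

The theorem also shows that the weak field expansion of the mass converges throughout the high temperature phase. We write $\chi(\beta)=\lim_{h\downarrow0}M(\beta J,h)/h$ for the susceptibility.

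\begin{cor}\label{cor2}
Fix $J$, $x\neq0$ and $\beta<\beta_c$. For all sufficiently small $|h|$ there is a convergent expansion $m_{(\beta J,h)}(x)=\sum_{k\geq0}a_kh^{2k}$, and $a_1\geq\chi(\beta)\|x\|_S$.
\end{cor}

Our proof does not use Theorem \ref{dg} or the existing Ornstein--Zernike estimates. We need a renewal structure whose weights are holomorphic in $\theta$, and we construct it directly. The corollaries are deduced at the end of Section \ref{final}.

\section{Preliminaries}

We write $|x|$ for the graph distance from $0$ to $x$, so that $\|x\|_S\leq|x|\leq C\|x\|_S$. Distances and diameters in $\Z^d$ refer to this metric, and $B_k(u)$ is the closed ball of radius $k$ about $u$. The cardinality of a set $X$ is $\#X$. We identify $\Theta$ with an open subset of $\R^{\#S/2+1}$, and we allow $\theta$ to be complex in finite sums such as $Z_\Lambda(\theta)$. The letters $C,c$ denote positive constants which may change from line to line. Since $Z_\Lambda$ and $G_\theta$ are even in $h$, it is enough to work near points with $h\geq0$.

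\subsection{Correlation inequalities}

We use the following known results.

\begin{prop}\label{ineq}
Let $\theta=(J,h)\in\Theta$ with $h\geq0$, and let $\Lambda$ be finite.
\begin{enumerate}[(i)]
\item For $A\subset\Lambda$, the expectation $\langle\prod_{u\in A}\sigma_u\rangle_{\Lambda,\theta}$ is non-negative and is non-decreasing in $J$, $h$ and $\Lambda$.
\item If $h$ is replaced by arbitrary real site-dependent fields, then the Ising measure on $\Lambda$ is stochastically increasing in those fields, and the covariance of $\sigma_u$ and $\sigma_v$ is at most $\langle\sigma_u\sigma_v\rangle_{\Lambda,(J,0)}$.
\item If $M^*(sJ)=0$ for some $s>1$, then $G_{(J,0)}(x)\leq Ce^{-c|x|}$ for all $x$.
\item $G_\theta(x+y)\geq G_\theta(x)G_\theta(y)$ for all $x,y$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (i) and the first half of (ii) follow from the Griffiths and FKG inequalities, see \cite[Chapter 3]{fv}. The second half of (ii) is due to Ding, Song and Sun \cite[Corollary 1.3]{dss}. Part (iii) is the theorem of Aizenman, Barsky and Fern\'andez \cite{abf}, see also \cite{dct}, and (iv) is due to Graham \cite{graham}.
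\end{proof}

\subsection{Partition functions at complex parameters}

The next lemma says that the cost of removing a site is holomorphic in $\theta$ and depends only weakly on distant parts of the volume. The arguments are those of Ruelle \cite{ruelle} and Lebowitz and Penrose \cite{lp} in a non-zero field, and of Dobrushin and Shlosman \cite{ds} in zero field. We give the details because we need free boundary conditions on arbitrary sets.

\begin{lma}\label{local}
Let $\theta_0=(J^0,h_0)\in\Omega$. There is a complex polydisc $U$ centred at $\theta_0$ on which $Z_\Lambda\neq0$ for every finite $\Lambda$. For $u\in\Lambda$ let $f_u(\Lambda)=\log(Z_{\Lambda\setminus\{u\}}/Z_\Lambda)$, with the branch which is real at $\theta_0$. Then there are $C,c>0$ such that on $U$:
\begin{enumerate}[(a)]
\item $|f_u(\Lambda)|\leq C$;
\item $|f_u(\Lambda)-f_u(\Lambda')|\leq Ce^{-ck}$ whenever $\Lambda\cap B_k(u)=\Lambda'\cap B_k(u)$;
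\item if $h_0=0$, then $|\langle\sigma_u;\sigma_v\rangle_{\Lambda,\theta}|\leq C$ for all $u,v\in\Lambda$.
\end{enumerate}
\end{lma}

\begin{proof}
Suppose first that $h_0>0$. Define
\[
P_\Lambda\big((z_u)_{u}\big)=\sum_{X\subset\Lambda}\ \prod_{u\in X}z_u\prod_{uv:\ u\in X,\ v\in\Lambda\setminus X}e^{-2J_{u-v}} .
\]
Then $Z_\Lambda$ is $\exp(\sum_{uv\subset\Lambda}J_{u-v}+h\#\Lambda)$ times the value of $P_\Lambda$ at $z_u\equiv e^{-2h}$. The exponential factor contributes to $f_u(\Lambda)$ a bounded term which depends only on $\Lambda\cap B_1(u)$.

Fix $e^{-2h_0}<r_1<r_2<r_3<1$. For $0<a<1$ the polynomial $1+a(z+z')+zz'$ of a single edge has no zeros with $|z|,|z'|<1$. By compactness, for complex $J$ near $J^0$ the edge polynomials have no zeros with $|z|,|z'|\leq r_3^{1/\#S}$. Apart from factors $1+z_u$ for isolated sites, $P_\Lambda$ is obtained from the product of the edge polynomials by Asano contractions, which replace $a_0+a_1z+a_2z'+a_3zz'$ by $a_0+a_3z$. If the former has no zeros with $|z|<r$, $|z'|<r'$, then the latter has none with $|z|<rr'$, because the product of the roots of $a_0+(a_1r+a_2r')\zeta+a_3rr'\zeta^2$ shows that $|a_3|rr'\leq|a_0|$. Hence $P_\Lambda\neq0$ when all $|z_u|<r_3$.

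Normalise $\log P_\Lambda$ to vanish at the origin. As $P_\Lambda$ is affine in each variable, $|\partial\log P_\Lambda/\partial z_v|\leq(r_3-r_2)^{-1}$ on the polydisc of radius $r_2$. The function $\varphi_\Lambda=\log P_{\Lambda\setminus\{u\}}-\log P_\Lambda$ vanishes when $z_v=0$ for all $v\in B_1(u)$, so it is bounded on that polydisc uniformly in $\Lambda$. This gives (a).

If the variables outside a set $X$ are set to zero, then $P_\Lambda$ factorises over the connected components of $X$ and depends only on the part of $\Lambda$ within distance $1$ of $X$. So each monomial in the Taylor series of $\varphi_\Lambda$ has a connected support which meets $B_1(u)$, and the terms of degree less than $k$ are determined by $\Lambda\cap B_k(u)$. By the Schwarz lemma, $|\varphi_\Lambda-\varphi_{\Lambda'}|\leq C(r_1/r_2)^k$ at $z_v\equiv z$ with $|z|\leq r_1$. This gives (b).

Now suppose that $h_0=0$. For $\tau\colon\Z^d\setminus\Lambda\to\{-1,0,1\}$ let $Z_\Lambda^\tau$ be the partition function with boundary condition $\tau$, that is, with the additional terms $J_{u-v}\sigma_u\tau_v$ for edges leaving $\Lambda$. Thus $Z^0_\Lambda=Z_\Lambda$. For real $\theta$ let $\mu^\tau_\Lambda$ be the corresponding measure. Since $\theta_0\notin\X$, Proposition \ref{ineq}(i)--(iii) bounds the covariance of $\sigma_u$ and $\sigma_w$ by $Ce^{-c|u-w|}$, uniformly in the volume, in the real fields and in real $J$ near $J^0$. Suppose that $\tau$ and $\tau'$ differ only at $v$. Interpolating the value at $v$ and using a monotone coupling, we find that the total variation distance between the marginals on a set $X\subset\Lambda$ satisfies
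\begin{equation}\label{tv}
d_{\mathrm{TV}}\big(\mu^\tau_\Lambda|_X,\mu^{\tau'}_\Lambda|_X\big)\leq\sum_{w\in X}\big|\mu^\tau_\Lambda(\sigma_w)-\mu^{\tau'}_\Lambda(\sigma_w)\big|\leq C_0\sum_{w\in X}e^{-c_0|w-v|}.
\end{equation}

Fix $l\geq1$ such that $q=\#B_l(0)$ satisfies $16C_0q^2e^{-c_0l}\leq1$, and put $\delta=1/(10q)$. Let $Y^\tau_\Lambda=Z^\tau_\Lambda(\theta)/Z^\tau_\Lambda(\theta_0)$. For $X\subset\Lambda$ we have
\begin{equation}\label{Y}
Y^\tau_\Lambda=\mu^\tau_\Lambda\big(e^{\epsilon(\sigma)}Y^\sigma_{\Lambda\setminus X}\big).
\end{equation}
Here the measure is taken at $\theta_0$, the configuration $\sigma$ equals $\tau$ outside $\Lambda$, and $\epsilon(\sigma)$ is the change from $\theta_0$ to $\theta$ in those terms of the exponent which involve $X$ but not $\Lambda\setminus X$. Choose $U$ so small that $|e^{\epsilon(\sigma)}-1|\leq\delta/10$ whenever $\#X\leq q$.

We prove by induction on $\#\Lambda$ that $Y^\tau_\Lambda\neq0$, and that $|Y^{\tau'}_\Lambda/Y^\tau_\Lambda-1|\leq\delta$ whenever $\tau$ and $\tau'$ differ at one site. This is clear for $\Lambda=\emptyset$. Let $v$ be a site for which $X=\Lambda\cap B_l(v)$ is non-empty, and let $Y_*$ be the value of $Y^\sigma_{\Lambda\setminus X}$ when $\sigma=1$ on $X$. By the inductive hypothesis $|Y^\sigma_{\Lambda\setminus X}/Y_*-1|\leq 2q\delta=1/5$. Then \eqref{Y} gives $|Y^\tau_\Lambda/Y_*-1|\leq1/4$, and in particular $Y^\tau_\Lambda\neq0$. Suppose next that $\tau'$ differs from $\tau$ only at $v$. We may assume that $X\neq\emptyset$, since otherwise $Y^{\tau'}_\Lambda=Y^\tau_\Lambda$. The function $Y^\sigma_{\Lambda\setminus X}$ does not depend on the values of $\sigma$ in $B_{l-1}(v)$, so \eqref{tv} and \eqref{Y} give
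\[
\frac{|Y^{\tau'}_\Lambda-Y^\tau_\Lambda|}{|Y_*|}\leq 2\cdot\frac{\delta}{10}\cdot\frac65+4q\delta\cdot C_0qe^{-c_0l}\leq\frac\delta2 .
\]
This completes the induction.

Taking $X=\{u\}$ in \eqref{Y} now shows that $|Y^\tau_\Lambda/Y^\sigma_{\Lambda\setminus\{u\}}-1|\leq2\delta$ for each of the three values $\sigma_u\in\{-1,0,1\}$. The case $\tau=0$, $\sigma_u=0$ gives (a), because $f_u(\Lambda)$ is uniformly bounded at $\theta_0$. The cases $\sigma_u=\pm1$ show that, under any boundary condition, the complex Gibbs probability of a value of one spin has modulus at most twice its value at $\theta_0$. Applying this twice gives (c).

Finally, for real $\theta$ the ratio $Z_\Lambda/Z_{\Lambda\setminus\{u\}}$ is the mean of $2\cosh(h+\sum_{v}J_{u-v}\sigma_v)$ under $\mu^0_{\Lambda\setminus\{u\}}$, where $v$ runs over the neighbours of $u$ in $\Lambda$. Conditioning on the spins outside $B_k(u)$ and applying \eqref{tv} at most $\#B_{k+1}(u)$ times proves (b) at the real points of $U$. A holomorphic function which is bounded by $1$ on $U$ and by $\epsilon$ at the real points of $U$ is bounded by a fixed positive power of $\epsilon$ on the polydisc of half the radius. (Apply the two-constants theorem in each variable in turn.) So (b) follows from (a) after shrinking $U$ and $c$.
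\end{proof}

By part (b), $f_u(\Lambda)$ extends to infinite sets $\Lambda$ as a uniform limit, and (a) and (b) continue to hold. For a finite set $V$ and $u\in V$, let $V_{<u}$ be the set of elements of $V$ which precede $u$ lexicographically, and put
\[
g(u,V)=2\exp\big(2f_u(\Z^d\setminus V_{<u})\big).
\]
Removing the sites of $V$ one at a time, we see that on $U$
\begin{equation}\label{prod}
\lim_{\Lambda\uparrow\Z^d}2^{\#V}\big(Z_{\Lambda\setminus V}/Z_\Lambda\big)^2=\prod_{u\in V}g(u,V).
\end{equation}

\subsection{Diagrams}

A \emph{diagram} $H$ is a finite subgraph of $\Z^d$, not necessarily induced, in which each edge is labelled \emph{odd} or \emph{even}. We denote its vertex set by $V=V(H)$. Its set of \emph{sources} $\partial H$ consists of the vertices which lie on an odd number of odd edges. We say that $H$ is \emph{rooted} at $R\subset V$ if every component of $H$ meets $R$. Let $\cC(x)$ be the set of connected diagrams which contain $0$ and $x$ and have $\partial H=\{0\}\triangle\{x\}$.

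Let $w(H)$ be the product of $\sinh 2J_{u-v}$ over the odd edges and $\cosh 2J_{u-v}-1$ over the even edges. Define
\[
W_\Lambda(H)=2^{\#V}w(H)\big(Z_{\Lambda\setminus V}/Z_\Lambda\big)^2,\qquad W(H)=w(H)\prod_{u\in V}g(u,V),
\]
with $W_\Lambda(H)=0$ unless $V\subset\Lambda$. We add a subscript $\theta$ when necessary. By \eqref{prod}, $W_\Lambda(H)\to W(H)$ for every $\theta\in\Omega$.

Part (a) of the next lemma is a form of the double random current representation \cite{aizenman} which is used in \cite{ott-field}. We derive it from two copies of the spins, as in \cite{lebowitz}. The proof of (b) uses the relation between currents and the random-cluster model described in \cite{lw}.

\begin{lma}\label{expansion}
Let $\Lambda$ be finite.
\begin{enumerate}[(a)]
\item If $0,x\in\Lambda$ and $\theta$ is any complex parameter with $Z_\Lambda\neq0$, then $\langle\sigma_0;\sigma_x\rangle_{\Lambda,\theta}=2\sum_{H\in\cC(x)}W_\Lambda(H)$.
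\item Let $\theta\in\Theta$, $A\subset R\subset\Lambda$ and $y,z\in R$. The sum of $W_\Lambda(H)$ over all diagrams which are rooted at $R$, have $\partial H=A$ and connect $y$ to $z$ is at most $\langle\sigma_y;\sigma_z\rangle_{\Lambda,\theta}$.
\end{enumerate}
\end{lma}

\begin{proof}
Consider two copies $\sigma,\sigma'$ of the model and let $D=\{u:\sigma_u\neq\sigma'_u\}$. Given $D$, their joint weight is that of a model with parameter $(2J,0)$ on $D$ times that of a model with parameter $2\theta$ on $\Lambda\setminus D$. On each edge inside $D$ we expand
\[
e^{2J_{u-v}\sigma_u\sigma_v}=1+(\cosh2J_{u-v}-1)+\sigma_u\sigma_v\sinh2J_{u-v},
\]
and then we sum over the spins. Give a diagram $\Gamma$ with vertex set $D\subset\Lambda$ the weight $\omega(\Gamma)=2^{\#D}w(\Gamma)Z_{\Lambda\setminus D}(2\theta)$. Since $\frac12\langle\sigma_y;\sigma_z\rangle$ is the mean of $\frac14(\sigma_y-\sigma_y')(\sigma_z-\sigma_z')$, we obtain
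\begin{equation}\label{two}
Z_\Lambda^2=\sum_{\partial\Gamma=\emptyset}\omega(\Gamma),\qquad
\tfrac12Z_\Lambda^2\langle\sigma_y;\sigma_z\rangle_{\Lambda,\theta}=\sum_{\substack{y,z\in V(\Gamma)\\ \partial\Gamma=\{y\}\triangle\{z\}}}\omega(\Gamma).
\end{equation}
Let $H$ be rooted at $R$, with $\partial H=A\subset R$. The diagrams $\Gamma$ with $\partial\Gamma=A$ whose components meeting $R$ make up $H$ are exactly the unions of $H$ with a sourceless diagram in $\Lambda\setminus V(H)$. By the first identity in \eqref{two}, applied in $\Lambda\setminus V(H)$, their total weight is $Z_\Lambda^2W_\Lambda(H)$. Every component has an even number of sources, so the case $R=\{0,x\}$ proves (a).

For (b) it is now enough to show the following for each $D\supset R$. Among diagrams with vertex set $D$, the sum of $w(\Gamma)$ over those which have sources $A$ and connect $y$ to $z$ is at most the sum over those which have sources $\{y\}\triangle\{z\}$. For each edge inside $D$ which is absent from $\Gamma$, insert the factor $1=e^{-2J_{u-v}}+(1-e^{-2J_{u-v}})$ and expand. Let $Q$ consist of the edges of $\Gamma$ together with the absent edges which take the second term, and let $O\subset Q$ be the set of odd edges. The total weight of a pair $(Q,O)$ is $\prod_{uv\in Q}\sinh2J_{u-v}\prod_{uv\notin Q}e^{-2J_{u-v}}$, which does not depend on $O$. If $\Gamma$ connects $y$ to $z$ then so does $Q$. For such a $Q$, the number of subsets $O$ with sources $\{y\}\triangle\{z\}$ equals the number with no sources, while the number with sources $A$ is either the same or zero. The claim follows.
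\end{proof}

\begin{lma}\label{tail}
Let $\theta\in\Omega$. There are $a,C>0$ such that for all $x\in\Z^d$,
\[
G_\theta(x)=2\sum_{H\in\cC(x)}W(H)\qquad\text{and}\qquad\sum_{H\in\cC(x)}W(H)e^{a\#V}\leq C.
\]
\end{lma}

\begin{proof}
It suffices to prove the inequality for $W_\Lambda$, uniformly in $\Lambda$, since we may then let $\Lambda\uparrow\Z^d$ in it and in Lemma \ref{expansion}(a). Fix $J$ and put $\phi(h)=\log(Z_{\Lambda\setminus V}/Z_\Lambda)$. For $h\geq0$, Proposition \ref{ineq}(i) gives
\begin{equation}\label{deriv}
\phi'(h)=\sum_{u\in\Lambda\setminus V}\langle\sigma_u\rangle_{\Lambda\setminus V}-\sum_{u\in\Lambda}\langle\sigma_u\rangle_\Lambda\leq-\sum_{u\in V}\langle\sigma_u\rangle_\Lambda\leq-\#V\tanh h.
\end{equation}
Hence $W_{\Lambda,(J,h)}(H)(\cosh h)^{2\#V}\leq W_{\Lambda,(J,0)}(H)$, and Lemma \ref{expansion}(a) settles the case $h\neq0$.

If $\theta=(J,0)$ we compare with an imaginary field instead. By Lemma \ref{local}(a), $\phi$ is holomorphic and bounded by $C\#V$ on a fixed disc about $0$. It is even with real Taylor coefficients, and by Proposition \ref{ineq}(i),
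\[
\phi''(0)=\sum_{u,v\in\Lambda\setminus V}\langle\sigma_u\sigma_v\rangle_{\Lambda\setminus V}-\sum_{u,v\in\Lambda}\langle\sigma_u\sigma_v\rangle_\Lambda\leq-\#V.
\]
By Cauchy's estimates there is $\epsilon>0$, independent of $\Lambda$ and $V$, for which the real number $\phi(i\epsilon)$ is at least $\phi(0)+\epsilon^2\#V/4$. Thus $W_{\Lambda,(J,0)}(H)e^{\epsilon^2\#V/2}\leq W_{\Lambda,(J,i\epsilon)}(H)$. The sum of the right hand side over $\cC(x)$ is uniformly bounded by Lemmas \ref{expansion}(a) and \ref{local}(c).
\end{proof}

In particular $0<G_\theta(x)\leq Ce^{-a|x|}$. Together with Proposition \ref{ineq}(iv) and Fekete's lemma, this shows that $m_\theta$ exists and is a norm, and that $G_\theta(x)\leq e^{-m_\theta(x)}$. The mass is the support function of the convex body
\[
\K_\theta=\{t\in\R^d:t\cdot x\leq m_\theta(x)\text{ for all }x\}.
\]
The series $\widehat G_\theta(t)=\sum_xe^{t\cdot x}G_\theta(x)$ converges in the interior of $\K_\theta$ and diverges outside $\K_\theta$.

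\subsection{Marked diagrams}

The factor $g(u,V)$ depends on all of $V$. We split it into positive terms, each of which depends only on a ball about $u$. The idea of obtaining exact renewals by randomising the range of dependence is used in a related setting by Ott and Velenik \cite{ov}.

\begin{lma}\label{marks}
Let $\theta_0\in\Omega$. There are $b,C>0$ and translation invariant functions $\psi_k(u,V)$, $k\geq0$, which are holomorphic in $\theta$ on a common neighbourhood of $\theta_0$ and real for real $\theta$, such that:
\begin{enumerate}[(a)]
\item $\psi_k(u,V)$ depends on $V$ only through $V\cap B_k(u)$, and $\sum_k\psi_k(u,V)=g(u,V)$;
\item $C^{-1}e^{-bk}\leq\psi_k(u,V)\leq Ce^{-bk}$ at $\theta_0$;
\item the ratio of the values of $\psi_k(u,V)$ at $\theta$ and at $\theta_0$ differs from $1$ by at most $C\|\theta-\theta_0\|$.
\end{enumerate}
\end{lma}

\begin{proof}
Let $g_k=g(u,V\cap B_k(u))$. By Lemma \ref{local} there are $b,\alpha,C>0$ such that $|g_k|\leq C$ and $|g_k-g_{k-1}|\leq Ce^{-2bk}$ on $U$, and $g_k\geq2\alpha$ at $\theta_0$. Put $\epsilon_k=\alpha(1-e^{-b})e^{-bk}$, so that $\sum_k\epsilon_k=\alpha$, and choose $k_0$ with $Ce^{-2bk}\leq\epsilon_k/2$ for all $k>k_0$. Define
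\[
\psi_k=\begin{cases}\epsilon_k&\text{if }k<k_0,\\ \epsilon_k+g_k-\alpha&\text{if }k=k_0,\\ \epsilon_k+g_k-g_{k-1}&\text{if }k>k_0.\end{cases}
\]
Then (a) and (b) hold. Also $|\psi_k|\leq Ce^{-bk}$ on $U$, so (c) follows on a smaller polydisc from Cauchy's estimates.
\end{proof}

A \emph{marked diagram} is a pair $\gamma=(H,\rho)$ where $\rho\colon V\to\{0,1,2,\ldots\}$. We call the sets $B_{\rho(u)}(u)$ the \emph{balls} of $\gamma$, and we put
\[
W(\gamma)=w(H)\prod_{u\in V}\psi_{\rho(u)}(u,V),\qquad|\gamma|=\sum_{u\in V}(1+\rho(u)).
\]
Let $\cM(x)$ be the set of marked diagrams with $H\in\cC(x)$. For real $\theta$ near $\theta_0$ the weights $W(\gamma)$ are positive, and their sum over $\cM(x)$ is $G_\theta(x)/2$.

At $\theta_0$ the numbers $W(H,\rho)/W(H)$ define a probability measure on $\rho$. Under this measure the radii are independent, and each equals $k$ with probability at most $Ce^{-bk}$. So after decreasing $a$, Lemma \ref{tail} gives
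\begin{equation}\label{mtail}
\sum_{\gamma\in\cM(x)}W_{\theta_0}(\gamma)e^{a|\gamma|}\leq C\qquad\text{for all }x\in\Z^d.
\end{equation}

\section{Proofs of results}

Fix $\theta_0\in\Omega$ and $t_0\in\partial\K_{\theta_0}$. Weights without a subscript are now taken at $\theta_0$. Let $\lambda=\max_{y\in S}t_0\cdot y>0$, let $\e\in S$ attain this maximum, and define the \emph{level} of a site by $L(u)=t_0\cdot u/\lambda$. Then $L(\e)=1$, the level changes by at most $1$ along each edge, and since $\pm t_0\in\K_{\theta_0}$,
\begin{equation}\label{apriori}
G_{\theta_0}(y)\leq e^{-\lambda|L(y)|}\qquad\text{for all }y\in\Z^d.
\end{equation}

We first split marked diagrams into irreducible pieces, which turns $\widehat G_\theta(t)$ into a geometric series. The main work is to show that irreducible diagrams are exponentially rare. As in \cite{civ08,ott-field} this is done by a coarse-graining followed by a local modification, although the volume bound \eqref{mtail} allows us to use a simple decomposition into slabs. The estimate is needed only at $(\theta_0,t_0)$. It implies that the ratio $F(\theta,t)$ of the geometric series is holomorphic near this point, and we finish by applying the implicit function theorem to the equation $F=1$.

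\subsection{The renewal equation}

An edge or a ball \emph{crosses} the level $\ell$ if it meets both $\{L<\ell\}$ and $\{L\geq\ell\}$. A \emph{cut} of $\gamma\in\cM(x)$ is an edge of $\gamma$ of the form $\{v-\e,v\}$, with $0<L(v)\leq L(x)$, such that no other edge of $\gamma$ and no ball of $\gamma$ crosses the level $L(v)$. A cut is an odd edge, since exactly one source lies on each side of it.

Let $\cI(x)\subset\cM(x)$ be the set of \emph{irreducible} marked diagrams, meaning those without cuts. We say that $\gamma\in\cM(x)$ is \emph{confined below} if all its balls lie in $\{L\geq0\}$, and \emph{confined above} if they all lie in $\{L<L(x)+1\}$. Put
\[
\Phi(\theta,t)=\sum_{x\in\Z^d}\sum_{\gamma\in\cI(x)}W_\theta(\gamma)e^{t\cdot x}.
\]
Let $\Phi_-$, $\Phi_+$ and $\Phi_0$ be the same sum restricted to diagrams which are confined below, confined above, and confined on both sides respectively. Finally let
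\[
E(\theta,t)=e^{t\cdot\e}\sinh2J_\e,\qquad F=E\Phi_0.
\]

\begin{lma}\label{renewal}
For real $\theta$ near $\theta_0$ and all $t\in\R^d$ we have, as an identity in $(0,\infty]$,
\[
\tfrac12\widehat G_\theta(t)=\Phi+\Phi_+E\,\Phi_-\sum_{k=0}^\infty F^k .
\]
\end{lma}

\begin{proof}
Suppose that $\gamma\in\cM(x)$ has $k\geq1$ cuts, with upper ends $v_1,\ldots,v_k$ in order of increasing level. Put $v_0=0$ and $v_{k+1}=x+\e$. The levels $L(v_1)<\cdots<L(v_k)$ divide $\Z^d$ into $k+1$ regions. The only edges of $\gamma$ between different regions are the cuts, each of which joins two consecutive regions, and every ball lies in a single region. Deleting the cuts therefore leaves one connected piece in each region. For $0\leq i\leq k$, the $i$th piece is the translate by $v_i$ of an element $\gamma_i\in\cM(v_{i+1}-\e-v_i)$. This element is confined below if $i>0$ and confined above if $i<k$. By Lemma \ref{marks}(a),
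\[
W_\theta(\gamma)=(\sinh2J_\e)^k\prod_{i=0}^kW_\theta(\gamma_i).
\]
Conversely, if pieces with these confinement properties are joined in order by odd edges in the direction $\e$, then each joining edge is a cut of the resulting diagram.

In such a concatenation, an edge $\{v-\e,v\}$ of the $i$th piece is a cut of the whole diagram if and only if it is a cut of that piece. Indeed, each of the other pieces lies, with its balls, on one side of the level $L(v)$. Moreover, the conditions that no joining edge crosses this level and that $0<L(v)\leq L(x)$ together amount to $L(v_i)<L(v)\leq L(v_{i+1}-\e)$. So diagrams with exactly $k$ cuts correspond bijectively to sequences of $k+1$ suitably confined irreducible pieces. Summing over $k$ and $x$ gives the result.
\end{proof}

\subsection{Decomposition into slabs}

Choose $\eta>0$ such that $m_{\theta_0}(x)\geq2\lambda\eta|x|$ for all $x\in\Z^d$, and put $\nu=(\lambda+1)/a$, with $a$ as in \eqref{mtail}. In this subsection we consider $x$ with $L(x)\geq\eta n$, where $n=|x|$, and diagrams $H\in\cC(x)$ with $\#V\leq\nu n$.

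Let $K\geq100$ be an integer and put $N=\lfloor L(x)/K\rfloor-1$. We always assume that $n$ is large in terms of $K$, so that $\eta n/(2K)\leq N\leq n/K$. Given an \emph{offset} $o\in\{1,\ldots,K\}$, the levels $\ell_j=o+jK$, $0\leq j\leq N$, divide $\Z^d$ into $N+2$ regions. These are $\{L<\ell_0\}$, which contains $0$, the \emph{slabs} $\{\ell_{j-1}\leq L<\ell_j\}$ for $1\leq j\leq N$, and $\{L\geq\ell_N\}$, which contains $x$. The \emph{core} of the $j$th slab is $\{\ell_{j-1}+K/4\leq L\leq\ell_j-K/4\}$.

Let $\Delta_u=\min_j|L(u)-\ell_j|$, and let $c_1$ be the decay rate in Lemma \ref{local}(b). For each $u$, the sum of $e^{-c_1\Delta_u}$ over the $K$ offsets is bounded independently of $K$. Hence every $H$ has an offset for which
\begin{equation}\label{offset}
\sum_{u\in V}e^{-c_1\Delta_u}\leq Cn/K,
\end{equation}
where $C$ is independent of $K$. We always use the least such offset. We call a slab \emph{thin} if the set of vertices of $H$ in its core has diameter at most $K^3$.

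\begin{lma}\label{thin}
If $K$ is sufficiently large, then for all sufficiently large $n$ the diagrams $H$ as above which have fewer than $N/2$ thin slabs have total weight at most $\exp(-t_0\cdot x-\lambda\eta n/20)$.
\end{lma}

\begin{proof}
The constants in this proof do not depend on $K$ or $x$. Let $H$ be such a diagram. Call an edge of $H$ a \emph{link} if its ends lie in different regions. Deleting the links leaves one diagram in each region, and we call these diagrams \emph{pieces}. Every component of a piece contains an end of a link. Following a path from $0$ to $x$, we find in the $j$th slab two ends of links $y_j,y_j'$ which are connected inside the slab and satisfy $L(y_j')-L(y_j)\geq K-2$.

The number of slabs which contain more than $K^2/2$ vertices is at most $2\nu n/K^2$, and this is at most $N/4$ when $K$ is large. We may therefore select $\lceil N/4\rceil$ slabs which are not thin and contain at most $K^2/2$ vertices each. In a selected slab, consider the vertices which can be reached from $y_j$ by jumps of length at most $K$ between vertices of the piece. They all lie within distance $K^3/2$ of $y_j$, so some vertex $z_j$ in the core is not among them. We split the piece into the part which can be reached and the part which cannot, and from now on we count these as two pieces. They are more than $K$ apart. In the second of them $z_j$ is connected to an end $z_j'$ of a link, and $|L(z_j)-L(z_j')|\geq K/4-1$.

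Let $R$ consist of $0$, $x$, the ends of the links and the vertices $z_j$. The ends of links have $\Delta_u\leq1$, so \eqref{offset} gives $\#R\leq r$ for an integer $r\leq Cn/K$ which does not depend on $H$. Each piece $H_i$ is rooted at $R\cap V(H_i)$, and this set contains its sources. A vertex $u$ is at distance at least $\min(K,\Delta_u)$ from every piece other than its own. By Lemma \ref{local}(b) and \eqref{offset},
\begin{equation}\label{split}
W(H)\leq C^{\#R}\exp\Big(C\sum_{u\in V}e^{-c_1\min(K,\Delta_u)}\Big)\prod_iW(H_i)\leq e^{Cn/K}\prod_iW(H_i),
\end{equation}
where the factor $C^{\#R}$ accounts for the weights of the links.

Define the \emph{record} of $H$ to consist of the offset, the set $R$, the labelled links, and the following data for each point of $R$: which of the at most two pieces in its region it belongs to, whether it is a source of that piece, and which of the roles $y_j,y_j',z_j,z_j'$ it plays, if any. The record and the pieces determine $H$.

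To count the records, traverse a spanning tree of $H$ starting from $0$, and list the points of $R$ in order of first visit. Their successive differences, padded with zeros, form a sequence of $r$ vectors of total length at most $2\nu n$. The number of such sequences is at most
\[
e^{2\nu n/K}\Big(\sum_{y\in\Z^d}e^{-|y|/K}\Big)^r\leq e^{2\nu n/K}(CK^d)^r.
\]
The remaining data can be chosen in at most $KC^r$ ways. Hence there are at most $K\exp(Cn\log K/K)$ records.

For a fixed record we sum over the pieces independently, using Lemma \ref{expansion}(b) in the limit $\Lambda\uparrow\Z^d$ together with \eqref{apriori}. The piece containing $y_j$ contributes at most $e^{-\lambda(K-2)}$, and the piece containing $z_j$ contributes at most $e^{-\lambda(K/4-1)}$. Each of the two outer pieces contributes at most $1$, by the case $y=z$ of the lemma. By \eqref{split} the total weight is therefore at most
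\[
K\exp\Big(\frac{Cn\log K}{K}-\lambda N(K-2)-\frac{\lambda N}{4}\Big(\frac K4-1\Big)\Big)
\leq K\exp\Big(\frac{C'n\log K}{K}+3\lambda K-\frac{17}{16}\,t_0\cdot x\Big),
\]
where we have used $NK\geq L(x)-2K$. Since $t_0\cdot x\geq\lambda\eta n$, the lemma follows by taking first $K$ and then $n$ large.
\end{proof}

\subsection{Analyticity of the renewal kernel}

We will create cuts by modifying a diagram inside a narrow layer. For this we need an elementary geometric fact.

\begin{lma}\label{layer}
Let $s\in\R$. Any two sites $y,z$ of the layer $\{s\leq L<s+3\}$ are joined inside the layer by a path of length at most $2|y-z|+2$.
\end{lma}

\begin{proof}
Each set $u+\Z\e$ contains exactly one site $\pi(u)$ with $s+1\leq L<s+2$, and every site $u$ of the layer is equal or adjacent to $\pi(u)$. If $uu'$ is an edge, then $\pi(u)+u'-u$ lies in the layer, is adjacent to $\pi(u)$, and is equal or adjacent to $\pi(u')$. Apply this along a shortest path from $y$ to $z$.
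\end{proof}

\begin{prop}\label{gap}
There exists $\kappa>0$ such that
\[
\sum_{x\in\Z^d}\sum_{\gamma\in\cI(x)}W(\gamma)e^{t_0\cdot x+\kappa|\gamma|}<\infty.
\]
\end{prop}

\begin{proof}
Write $n=|x|$. It is enough to prove that for all large $n$,
\begin{equation}\label{goal}
\sum_{\gamma\in\cI(x)}W(\gamma)\leq Ce^{-t_0\cdot x-cn}.
\end{equation}
Indeed $t_0\cdot x\leq\lambda n$, so \eqref{goal}, \eqref{mtail} and H\"older's inequality bound the inner sum in the proposition, for $\kappa=\epsilon a$, by $(Ce^{-cn})^{1-\epsilon}(Ce^{\lambda n})^\epsilon$. This is summable over $x$ when $\epsilon$ is small. The finitely many remaining $x$ are covered by \eqref{mtail}.

If $L(x)<\eta n$, then \eqref{goal} follows from $G_{\theta_0}(x)\leq e^{-2\lambda\eta n}$. So assume that $L(x)\geq\eta n$. We discard three families of marked diagrams, each of which satisfies a bound of the form \eqref{goal}. The first consists of those with $\#V>\nu n$, for which we use \eqref{mtail} and the choice of $\nu$. The second consists of the remaining ones with fewer than $N/2$ thin slabs, for which we use Lemma \ref{thin}.

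For the third family, call a ball \emph{long} if its radius exceeds $K/16$, and let $T$ be the sum of the radii of the long balls. Given $H$ the radii are independent, so the mean of $e^{bT/2}$ is at most $(1+Ce^{-bK/32})^{\nu n}$. If $K$ is large, it follows that the event $T>\eta n/300$ has conditional probability at most $e^{-b\eta n/1200}$. In view of \eqref{apriori} we may discard this event as well. We now fix $K$.

Call a slab \emph{good} if it is thin and meets no long ball. A long ball of radius $\rho$ meets at most $2\rho/K+2\leq34\rho/K$ slabs. So if $T\leq\eta n/300$, the long balls meet at most $N/4$ slabs. Every marked diagram which has not been discarded therefore has at least $N/4$ good slabs. Let $\mathcal G$ be the set of those which are irreducible and have a given offset. As there are only $K$ offsets, it remains to bound the weight of $\mathcal G$.

Let $\gamma\in\mathcal G$ and consider a good slab. By a fixed rule choose a vertex $v$ of $\gamma$ whose level $\ell$ is within $1$ of the middle level of the slab. Such a vertex exists because $\gamma$ connects $0$ to $x$. The ends of the edges of $\gamma$ which cross the level $\ell$ lie in the core, and hence within distance $K^3$ of $v$. We modify $\gamma$ in four steps.
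\begin{enumerate}[(1)]
\item Delete all the edges which cross the level $\ell$, and insert the edge $\{v-\e,v\}$.
\item Using Lemma \ref{layer}, join the lower end of each deleted edge to $v-\e$ inside $\{\ell-3\leq L<\ell\}$, and join its upper end to $v$ inside $\{\ell\leq L<\ell+3\}$. Add the vertices and edges of these paths which are not yet present. Label all new edges, including the inserted one, even.
\item The paths and the inserted edge form a connected graph. The set of sources now differs from $\{0,x\}$ by an even number of vertices of this graph. Pair these vertices by paths in the graph and exchange the two labels along each path in turn, so that the sources are again $0$ and $x$.
\item Give radius $0$ to every new vertex, and to every old vertex whose ball meets $\{|L-\ell|\leq3\}$.
\end{enumerate}
The result is connected, belongs to $\cM(x)$ and has $\{v-\e,v\}$ as a cut.

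Since the slab is good, the old balls in step (4) have radius at most $K/16$, and so they lie in the core. Thus all the changes take place in the core and within distance $3K^3$ of $v$. No other ball contains a new vertex, so the factors $\psi$ of all other vertices are unchanged. Only boundedly many factors of the weight are altered, and by Lemma \ref{marks}(b) each of them is bounded above and below by positive constants depending on $K$.

Modifications in different slabs do not interfere with each other. For a set $I$ of good slabs, let $\gamma_I$ be the result of modifying $\gamma$ in every slab of $I$. Then
\[
W(\gamma)\leq C_1^{\#I}W(\gamma_I)
\]
for a constant $C_1\geq1$ which does not depend on $x$, $\gamma$ or $I$.

We claim that $\gamma_I$ determines $I$. Each slab of $I$ contains the upper end of a cut of $\gamma_I$. On the other hand, if a site $v'$ lies in no slab of $I$, then the edges and balls which cross the level $L(v')$ are the same for $\gamma_I$ as for $\gamma$. Since $\gamma$ is irreducible, $v'$ cannot be the upper end of a cut of $\gamma_I$. This proves the claim.

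In the core of each slab of $I$, the vertices of $\gamma_I$ form a set of diameter at most $6K^3$ which contains the vertices of $\gamma$ in that core. The radii of $\gamma$ there are at most $K/16$, and outside these cores $\gamma$ and $\gamma_I$ agree. After increasing $C_1$, it follows that at most $C_1^{\#I}$ elements of $\mathcal G$ give rise to the same $\gamma_I$. Summing over all sets $I$ of good slabs we obtain
\[
(1+C_1^{-2})^{N/4}\sum_{\gamma\in\mathcal G}W(\gamma)\leq\sum_{\gamma\in\mathcal G}\sum_IC_1^{-2\#I}W(\gamma)\leq\sum_{\gamma\in\mathcal G}\sum_IC_1^{-\#I}W(\gamma_I)\leq\sum_{\gamma'\in\cM(x)}W(\gamma').
\]
The last sum is at most $e^{-t_0\cdot x}$ by \eqref{apriori}. Since $N\geq\eta n/(2K)$, this proves \eqref{goal}.
\end{proof}

\begin{cor}\label{holo}
The functions $\Phi$, $\Phi_+$, $\Phi_-$ and $F$ are holomorphic on a complex neighbourhood $\mathcal N$ of $(\theta_0,t_0)$. At each real point $(\theta,t)\in\mathcal N$ we have $t_0\cdot\nabla_tF>0$, the Hessian $\nabla_t^2F$ is positive definite, and
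\[
t\in\K_\theta\quad\text{if and only if}\quad F(\theta,t)\leq1.
\]
\end{cor}

\begin{proof}
A marked diagram $\gamma\in\cM(x)$ has at most $\#S\,|\gamma|$ edges, and $|x|\leq|\gamma|$. So Lemma \ref{marks}(c) gives
\[
\big|W_\theta(\gamma)e^{t\cdot x}\big|\leq W_{\theta_0}(\gamma)e^{t_0\cdot x}\exp\big(C(\|\theta-\theta_0\|+\|t-t_0\|)|\gamma|\big).
\]
By Proposition \ref{gap} the four series converge uniformly near $(\theta_0,t_0)$, and their sums are holomorphic.

For real $\theta$ we can write $F=\sum_yp_\theta(y)e^{t\cdot y}$, where $p_\theta\geq0$ is supported in $\{L\geq1\}$. The single vertex with radius $0$ shows that $p_\theta(\e)>0$, so $t_0\cdot\nabla_tF>0$. If $y\in S\setminus\{\e\}$ and $L(y)\geq0$, then the single odd edge $\{0,y\}$ with both radii $0$ is irreducible and confined on both sides. Hence $p_\theta(\e+y)>0$. Since $S$ is symmetric and spans $\R^d$, the support of $p_\theta$ spans $\R^d$, and so the Hessian is positive definite.

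By Lemma \ref{renewal}, $\widehat G_\theta(t)$ is finite exactly when $F(\theta,t)<1$. If $F(\theta,t)<1$, it follows that $t\in\K_\theta$. The same holds if $F(\theta,t)=1$, because $\K_\theta$ is closed and $\nabla_tF\neq0$. If $F(\theta,t)>1$, then $\widehat G_\theta$ is infinite on a neighbourhood of $t$. This neighbourhood misses the interior of the convex body $\K_\theta$, and therefore $t\notin\K_\theta$.
\end{proof}

\subsection{Proofs of main results}\label{final}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\theta_0\in\Omega$ and $x_0\in\R^d\setminus\{0\}$. Choose $t_0\in\partial\K_{\theta_0}$ which maximises $t\cdot x_0$ over $\K_{\theta_0}$, and let $F$ be the function constructed above. By Corollary \ref{holo} we have $F(\theta_0,t_0)=1$ and $x_0=s_0\nabla_tF(\theta_0,t_0)$ for some $s_0>0$. Consider the equations
\[
s\nabla_tF(\theta,t)=x,\qquad F(\theta,t)=1
\]
in the unknowns $(t,s)$. Their Jacobian matrix at the given solution is
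\[
\begin{pmatrix}s_0\nabla_t^2F&\nabla_tF\\(\nabla_tF)^{\mathsf T}&0\end{pmatrix},
\]
which is invertible because $\nabla_t^2F$ is positive definite and $\nabla_tF\neq0$. By the implicit function theorem there is a real analytic solution $t(\theta,x)$, $s(\theta,x)>0$ near $(\theta_0,x_0)$. By Corollary \ref{holo}, $x$ is an outward normal to the convex body $\K_\theta$ at the boundary point $t(\theta,x)$. Hence $m_\theta(x)=t(\theta,x)\cdot x$, which is real analytic near $(\theta_0,x_0)$.

Next let $0<h_1<h_2$. Integrating the first inequality in \eqref{deriv} and letting $\Lambda\uparrow\Z^d$, we obtain
\[
W_{(J,h_2)}(H)\leq W_{(J,h_1)}(H)\exp\Big(-2\#V\int_{h_1}^{h_2}M(J,h)\,\mathrm dh\Big).
\]
If $x\in\Z^d$ and $H\in\cC(nx)$, then $\#V\geq n\|x\|_S$. So Lemma \ref{tail} gives
\begin{equation}\label{increment}
m_{(J,h_2)}(x)-m_{(J,h_1)}(x)\geq2\|x\|_S\int_{h_1}^{h_2}M(J,h)\,\mathrm dh\geq2\|x\|_SM^*(J)(h_2-h_1).
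\end{equation}
This extends to all $x\in\R^d$ by homogeneity and continuity, and \eqref{slope} follows.

Finally suppose that $M^*(J)>0$ and $x\neq0$. The function $h\mapsto m_{(J,h)}(x)$ is even, so a differentiable extension of it to $h=0$ would have derivative zero there. This contradicts \eqref{increment}. Every neighbourhood of a point of $\X$ contains such a point $(J,0)$, and the last assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
If $\beta<\beta'<\beta_c$, then all couplings near $\beta J$ are bounded above by $\beta'J$. By Proposition \ref{ineq}(i) the function $M^*$ vanishes near $\beta J$, and so $(\beta J,0)\in\Omega$. Thus $(\beta J,h)\in\Omega$ whenever $(\beta,h)$ is not on the coexistence line, and Theorem \ref{main} gives the analyticity. Every neighbourhood of a point of the coexistence line contains a point $(\beta,0)$ with $M^*(\beta J)>0$, and we have just seen that the mass has no differentiable extension in $h$ at such a point.
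\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
By Corollary \ref{cor1} the even function $h\mapsto m_{(\beta J,h)}(x)$ is analytic at $0$, which gives the expansion. Dividing \eqref{slope} by $2h$ and letting $h\downarrow0$ gives $a_1\geq\chi(\beta)\|x\|_S$.
\end{proof}

\end{document}
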